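# Exponential lower bounds for the rank of ACM and Ulrich bundles on hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each fixed degree d, we prove that every non-split ACM bundle on every smooth hypersurface of degree d has rank exponential in the dimension n. For bundles of small regularity we obtain the optimal exponent n/2. For Ulrich bundles we prove the Buchweitz–Greuel–Schreyer bound $2^{\lfloor (n-1)/2\rfloor}$ in all degrees and all characteristics. These results replace a splitting theorem of Biswas and Ravindra, which we show is false without a hypothesis on the rank.

## 1. Introduction

Let $K$ be an algebraically closed field, let $S=K[x_0,\dots,x_{n+1}]$, and let $\mathfrak m=(x_0,\dots,x_{n+1})$. Throughout, $X=\{f=0\}\subset\mathbb P^{n+1}$ is a smooth hypersurface of degree $d\ge2$ and dimension $n\ge1$.

A vector bundle $E$ on $X$ is *ACM* if $H^i(E(j))=0$ for $0<i<n$ and all $j$. It is *split* if it is a sum of bundles $\mathcal O_X(j)$. A bundle of rank $r>0$ is *Ulrich* if it has a resolution
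$$0\to\mathcal O_{\mathbb P^{n+1}}(-1)^{rd}\to\mathcal O_{\mathbb P^{n+1}}^{rd}\to E\to0 .$$

### Previous results

Put $q=\lfloor n/2\rfloor$. Biswas and Ravindra [BR, Theorem 1.3] consider an ACM bundle $E$ on a general hypersurface, with $\operatorname{reg}E$ and $\operatorname{reg}E^\vee$ at most $qd-2q-2$. They state that every nonzero class in $H^q(E\otimes\Omega^q_X)$ yields a trivial summand of $E$. For $n\ge 4$ they deduce that initialized ACM bundles of small regularity split, and that there is no universal Ulrich bundle if $d\geq 3$. Section 7 gives counterexamples to all three statements. So the question is below which *rank* such splitting holds.

Buchweitz, Greuel and Schreyer [BGS] conjectured that a non-split ACM bundle has rank
$$r\ge 2^{\lfloor (n-1)/2\rfloor}.\tag{BGS}$$
Ravindra and Tripathi [RT] conjectured $r\ge2^{\lfloor (n+1)/2\rfloor}$ on general hypersurfaces of high degree. This is the Franchetta-type conjecture that motivates [BR].

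*Arbitrary ACM bundles.* Bruns's inequality [Br] gives $r\ge n/2$. There are sharper results in ranks 2 and 3; see [RT] and its references. Exponential bounds are known in special situations. Erman [Er2] treats the generic polynomial of given degree and strength, and Polishchuk [Po] treats $\mathbb Z/2$-equivariant factorizations under a non-vanishing hypothesis. See also [BW]. To my knowledge, no superlinear bound valid for all non-split ACM bundles was known in any degree $d\ge3$.

*Ulrich bundles.* Bläser, Eisenbud and Schreyer [BES] studied this case of (BGS) and proved $r\ge\sqrt{n+2}-1$. Lopez, Raychaudhury and Takahashi [LRT] proved a linear bound over $\mathbb C$, which gives $r\ge n-2$ for $n\ge43$. The recent preprints [K1, K2] prove divisibility conditions on $r$. In particular, [K1] proves (BGS) for Ulrich bundles when $d$ is even and the characteristic is zero.

### New results

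Put $a=d-1$ if $\operatorname{char}K\nmid d$, and $a=d$ otherwise.

**Theorem A.** *Every ACM bundle on $X$ of rank*
$$r<\frac{1}{d\,\bigl(4a(n+1)\bigr)^{1/4}}\;\exp\Bigl(\frac{n-1}{4a}\Bigr)$$
*is split.*

There is no generality hypothesis on $X$ and no regularity hypothesis on the bundle. The bound is exponential in $n$ for fixed $d$, and superpolynomial whenever $d=o(n/\log n)$. Corollary 7.2 gives the resulting statement on Hodge classes. Small regularity improves the exponent.

**Theorem B.** *Let $E$ be a non-split ACM bundle of rank $r$ on $X$. Suppose that $\operatorname{reg}E+\operatorname{reg}E^\vee\le (w+1)d/2$ for an integer $0\le w\le n-1$. Then*
$$(rd)^2\ \ge\ \frac{2^{\,n+w-1}\,(w!)^3}{(n+1)^{3w+1}\,d^{\,w}} .$$
*In particular, if $d$ is fixed and $\operatorname{reg}E+\operatorname{reg}E^\vee=o(n)$, then $r\ge2^{n/2-o(n)}$.*

The exponent $n/2$ is optimal. For $d$ and $n$ even, factor $x^d+y^d$ into two forms of degree $d/2$, and take the tensor product of $(n+2)/2$ such factorizations. This gives a bundle of rank $2^{n/2-1}$ on the complex Fermat hypersurface, with $w=2$.

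**Theorem C.** *Every Ulrich bundle on $X$ has rank $r\ge2^{\lfloor (n-1)/2\rfloor}$. Moreover, there is an absolute constant $c>0$ such that $r\ge c\,n^{1/12}\,2^{n/2}$ whenever $d\ge3$.*

Thus (BGS) holds for all Ulrich bundles. Spinor bundles on quadrics attain equality. For $d\ge3$ and $n$ larger than an absolute constant, Ulrich bundles also satisfy the Ravindra–Tripathi bound, on every smooth hypersurface.

We do not prove (BGS) for arbitrary ACM bundles, and Theorem A is vacuous when $d\geq n$. The divisibility results of [K1, K2] carry information that our inequalities do not.

**Method and credit.** We pair complexes of free modules with bundles on $(\mathbb P^1)^M$ whose cohomology is prescribed. This device comes from Boij–Söderberg theory, as developed by Eisenbud and Schreyer [ES]. Erman [Er1] used that theory to bound Betti numbers of modules of small regularity. The new step is to apply the pairing to the endomorphisms of a matrix factorization and to follow the identity endomorphism through it.

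## 2. Test bundles

Let $Y=(\mathbb P^1)^M$. Multiplication of binary linear forms gives a morphism $\tau:Y\to\mathbb P^M$ with $\tau^*\mathcal O(1)=\mathcal O(1,\dots,1)$. Twists on $Y$ refer to this line bundle.

**Lemma 2.1.** *Let $0<z_1\le\dots\le z_M$ be rational, and put $g(t)=\prod_i(1-t/z_i)$. There is a vector bundle $V$ on $Y$ with $h^0(V)>0$ such that, for every integer $j$,*
$$h^p(V(-j))=\begin{cases}h^0(V)\,|g(j)|&\text{if }p=\#\{i:z_i<j\},\\0&\text{otherwise.}\end{cases}$$

*Proof.* Let $V_i$ be a sum of copies of $\mathcal O_{\mathbb P^1}(\lfloor z_i\rfloor-1)$ and $\mathcal O_{\mathbb P^1}(\lfloor z_i\rfloor)$ with slope $z_i-1$. Then $\chi(V_i(-j))=(z_i-j)\operatorname{rk}V_i$. Also $H^1(V_i(-j))=0$ for $j\le z_i$, and $H^0(V_i(-j))=0$ for $j>z_i$. Take $V=V_1\boxtimes\dots\boxtimes V_M$ and apply the Künneth formula. ∎

## 3. An inequality for matrix factorizations

Let $E$ be a non-split ACM bundle of rank $r$. Removing summands $\mathcal O_X(j)$ does not increase the rank or either regularity, so we assume that there are none.

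By Eisenbud [Ei], the module $H^0_*(E)$ is the cokernel of a map $A:F_1\to F_0$ belonging to a graded matrix factorization $(A,B)$. This means that
$$F_0=\bigoplus_{u=1}^mS(-a_u),\qquad F_1=\bigoplus_{u=1}^mS(-b_u),\qquad B:F_0(-d)\to F_1,$$
and $AB=BA=f\cdot\mathrm{id}$. Since $H^0_*(E)$ has no free summand over $S/(f)$, we may take all entries of $A$ and $B$ in $\mathfrak m$. As $\det A$ is a nonzero scalar multiple of $f^r$,
$$1\le m\le rd.\tag{3.1}$$

Put $G_{2i}=F_0(-id)$ and $G_{2i+1}=F_1(-id)$. Let $\delta:G_i\to G_{i-1}$ be given alternately by $A$ and $B$. For $p\in\mathbb Z$, let $C_p$ be the graded module of 2-periodic families of maps $G_i\to G_{i+p}$. Thus
$$C_p=\operatorname{Hom}(G_0,G_p)\oplus\operatorname{Hom}(G_1,G_{p+1})=\bigoplus_jS(-j)^{\beta_{p,j}},\qquad \sum_j\beta_{p,j}=2m^2 .$$
With composition and the differential $\partial\phi=\delta\phi-(-1)^p\phi\delta$, the complex $C$ is a differential graded algebra. We need two of its properties.

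**(i) The identity is a cycle and a minimal generator.** Let $\varepsilon:C_0\to S$ be the $(1,1)$ entry of the component in $\operatorname{End}(G_0)$. Then $\varepsilon(\mathrm{id})=1$, and $\varepsilon(\partial C_1)\subset\mathfrak m$. Hence $\varepsilon\partial$ vanishes on every summand $S(-j)$ of $C_1$ with $j\le0$.

**(ii) A Koszul complex maps to $C$.** Let $g_1,\dots,g_s$ be the partial derivatives of $f$, together with $f$ itself if $\operatorname{char}K\mid d$. They have degree at most $a$. They have no common zero in $\mathbb P^{n+1}$, because $X$ is smooth.

There are homogeneous $\lambda_i\in C_1$ with $\partial\lambda_i=g_i\cdot\mathrm{id}$. For a partial derivative, differentiate $\delta^2=f$. For $f$, take $B$ on the even $G_i$ and $0$ on the odd ones. Let $\mathcal K$ be the Koszul complex of the $g_i$. By the Leibniz rule,
$$e_{i_1}\wedge\dots\wedge e_{i_p}\longmapsto\lambda_{i_1}\cdots\lambda_{i_p}\qquad(i_1<\dots<i_p)$$
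is a degree-preserving chain map $\mathcal K\to C$ sending $1$ to $\mathrm{id}$.

Left multiplication by $\lambda_i$ is a null-homotopy for $g_i$ on $C$. So the sheafification of $C$ on $\mathbb P^{n+1}$ is locally contractible, as is that of $\mathcal K$. Both stay exact after any pullback.

**Proposition 3.1.** *Let $1\le M\le n+1$, let $0=z_0<z_1\le\dots\le z_M$ be real, and put $g(t)=\prod_{i=1}^M(1-t/z_i)$. Suppose that $z_M\ge(M+1)a$, or that all generators of $C_{M+1}$ have degree at most $z_M$. Then*
$$1\le\sum_{p=1}^M\ \sum_{z_{p-1}<j<z_p}\beta_{p,j}\,|g(j)| .$$

*Proof.* The right side is continuous in the $z_i$, because the terms indexed by $j$ vanish when some $z_i$ equals $j$. Approximating from above, we may assume that the $z_i$ are rational.

Take $V$ from Lemma 2.1. Pull $C$ back along $Y\to\mathbb P^M\subset\mathbb P^{n+1}$ and tensor with $V$. The cycle sheaves $Z_p$ fit into exact sequences
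$$0\to Z_p\to C_p\otimes V\to Z_{p-1}\to0 .$$
The cycle $\mathrm{id}$ gives an injection $\theta_0:H^0(V)\to H^0(Z_0)$. Composing with connecting homomorphisms gives maps
$$\theta_p:H^0(V)\to H^p(Z_p).$$
Put $U_p=\ker\theta_p$, so that $0=U_0\subset U_1\subset\cdots$.

*We have $U_M=H^0(V)$.* Since $\dim Y=M$, the group $H^M(Z_M)$ is a quotient of $H^M(C_{M+1}\otimes V)$. Under the second hypothesis it vanishes. Under the first hypothesis, all generators of $\mathcal K_{M+1}$ have degree at most $z_M$, so the corresponding group for $\mathcal K$ vanishes. By (ii) and naturality, $\theta_M$ factors through that group. In both cases $\theta_M=0$.

*The quotients for $p\ge2$.* The map $\theta_{p-1}$ embeds $U_p/U_{p-1}$ in the kernel of $H^{p-1}(Z_{p-1})\to H^p(Z_p)$. This kernel is a quotient of $H^{p-1}(C_p\otimes V)$. By Lemma 2.1,
$$\dim U_p/U_{p-1}\le h^0(V)\sum_{z_{p-1}<j<z_p}\beta_{p,j}|g(j)|.\tag{3.2}$$

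*The case $p=1$.* If $v\in U_1$, then $\mathrm{id}\otimes v=\partial y$ for some $y\in H^0(C_1\otimes V)$. Hence $v=\varepsilon\partial y$. By (i), only the summands $S(-j)$ of $C_1$ with $j>0$ contribute. So (3.2) also holds for $p=1$.

Sum (3.2) over $1\le p\le M$ and divide by $h^0(V)$. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem A

We choose $g$ to be small at all integers between $0$ and $z_M$ other than $0$. Put $T=(n+2)a-1$, so $T\ge n+1$. Consider the discrete Chebyshev polynomial
$$t_n(x)=n!\,\Delta^n\left[\binom xn\binom{x-T}n\right],$$
where $\Delta$ is the forward difference. By [Sz, §2.8], it is the orthogonal polynomial of degree $n$ for counting measure on $\{0,\dots,T-1\}$, and
$$\sum_{x=0}^{T-1}t_n(x)^2=\frac{T}{2n+1}\prod_{i=1}^n(T^2-i^2).$$
In particular its roots are real and lie in $(0,T-1)$. At $x=-1$ only one term of the $n$-th difference is nonzero, which gives $|t_n(-1)|=\prod_{i=1}^n(T+i)$.

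Apply Proposition 3.1 with $M=n+1$ and
$$g(t)=\Bigl(1-\frac t{T+1}\Bigr)\frac{t_n(t-1)}{t_n(-1)} .$$
Its largest root is $z_M=T+1=(M+1)a$. We have
$$\sum_{j=1}^Tg(j)^2\le\frac T{2n+1}\prod_{i=1}^n\frac{T-i}{T+i}\le a\exp\Bigl(-\frac{n(n+1)}T\Bigr)\le a\exp\Bigl(-\frac{n-1}a\Bigr).$$
Here we used $(1-x)/(1+x)\le\exp(-2x)$ for $0\le x<1$, and $n(n+1)\ge(n-1)(n+2)$.

The $n+1$ intervals $(z_{p-1},z_p)$ are disjoint, and each $C_p$ has rank $2m^2$. Bound $|g(j)|$ by its largest value at an integer of each interval, and apply Cauchy–Schwarz. This gives
$$1\le2m^2\sqrt{n+1}\,\Bigl(\sum_{j=1}^Tg(j)^2\Bigr)^{1/2}.$$
Therefore
$$m^4\ge\frac{\exp((n-1)/a)}{4a(n+1)},$$
and (3.1) proves the theorem. ∎

### Proof of Theorem B

Put $e=d/2\ge1$, $\alpha=\operatorname{reg}E$, $\alpha'=\operatorname{reg}E^\vee$ and $\mu=\alpha+\alpha'$. The minimal resolution of $H^0_*(E^\vee)$ is $F_0^*(-d)\to F_1^*(-d)$. Reading the regularities from the two resolutions gives
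$$d-1-\alpha'\le a_u\le\alpha,\qquad d-\alpha'\le b_u\le\alpha+1 .$$
The degree of a generator of $C_p$ differs from $pe$ by $a_u-a_v$, by $b_u-b_v$, or by $\pm(b_u-a_v-e)$. Each of these has absolute value at most $\mu-e\le we$. So
$$\beta_{p,j}\ne0\ \Longrightarrow\ (p-w)e\le j\le(p+w)e.\tag{4.1}$$

Put $h=\lfloor(n+3-w)/2\rfloor\ge2$, $P=h+w$ and $M=2h+w-2$. Then $M\in\{n,n+1\}$ and $P\le M$. Choose
$$z_i=\max\{i,(i-w)e\}\quad(1\le i<P),\qquad z_i=(i+1+w)e\quad(P\le i\le M).$$
By (4.1), the second hypothesis of Proposition 3.1 holds.

Only $p=P$ contributes to the sum in that proposition. For $p>P$, the generators of $C_p$ have degree at most $z_{p-1}$. For $p<P$, either they have degree at least $z_p$, or $z_p=p$ and $(z_{p-1},z_p)$ contains no integer. Thus $1\le2m^2|g(j)|$ for some $j\in(z_{P-1},z_P)$.

Write $x=j/e$. We have $z_i\ge i$ for $i\le w$, and $z_{w+i}\ge ie$ for $1\le i\le h-1$. The roots larger than $j$ are $(2P-i)e$ for $1\le i\le h-1$. Also $j\le Pd$. By the inequality of arithmetic and geometric means,
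$$|g(j)|\le\frac{(Pd)^w}{w!}\prod_{i=1}^{h-1}\frac{(x-i)(2P-i-x)}{i(2P-i)}\le\frac{(Pd)^w}{w!}\prod_{i=1}^{h-1}\frac{(P-i)^2}{i(2P-i)} .$$
The last product equals
$$\frac{(P-1)!^2}{(2P-1)!}\cdot\frac{(P+w)!}{(P-w-1)!}\cdot\frac1{w!^2}.$$
The first factor is $\int_0^1(t(1-t))^{P-1}dt\le4^{1-P}$. The second is $\prod_{i=-w}^w(P+i)\le P^{2w+1}$. Hence
$$1\le2m^2\,4^{1-P}\,P^{3w+1}d^{\,w}/w!^3 .$$
Now use $2P-2=M+w\ge n+w$, $P\le n+1$, and (3.1). The last assertion of the theorem follows because $w!/(n+1)^w=\exp(-o(n))$ when $w=o(n)$. ∎

## 5. An exact inequality for Ulrich bundles

Write $(y)_k=y(y+1)\cdots(y+k-1)$ and $u=1/d$. Define
$$R_k(d)=\frac{(2k+2)!}{k!\,(k+1)!}\cdot\frac1d\sum_{j=0}^{d-1}\frac{(1-u-ju)_{k+1}\,(1-ju)_k}{(1-u)_{k+1}\,(1+u)_k}.$$

**Theorem 5.1.** *If $n=2k+1$ and $E$ is an Ulrich bundle of rank $r$ on $X$, then $r^2\ge R_k(d)$.*

*Proof.* Put $m=rd$. Let $\pi:X\to\mathbb P^n$ be the projection from a point outside $X$. It is finite and flat, with
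$$\pi_*\mathcal O_X=\bigoplus_{j=0}^{d-1}\mathcal O(-j),\qquad\pi_*E=\mathcal O^m .$$
Duality for $\pi$ gives $\pi_*(F^\vee(d-1))\cong(\pi_*F)^\vee$ for every vector bundle $F$ on $X$. So $\pi_*E^\vee=\mathcal O(1-d)^m$, and the bundle $\mathcal A=\pi_*(E^\vee\otimes E)$ satisfies $\mathcal A^\vee\cong\mathcal A(d-1)$.

*Step 1: vanishing.* The matrix factorization of $E$ gives the exact sequence
$$0\to E(-d)\to\mathcal O_X(-1)^m\to\mathcal O_X^m\to E\to0 .$$
Tensoring with $E^\vee$ and pushing forward gives
$$0\to\mathcal A(-d)\to\mathcal O(-d)^{m^2}\to\mathcal O(1-d)^{m^2}\to\mathcal A\to0.\tag{5.1}$$
Splicing twists of (5.1) gives a resolution of $\mathcal A$ whose $p$-th term, for $p\ge 1$, is $\mathcal O(-d_p)^{m^2}$, where
$$(d_1,d_2,d_3,d_4,\dots)=(d-1,\ d,\ 2d-1,\ 2d,\ \dots).$$

On $Y=(\mathbb P^1)^n$ take $L=\mathcal O(d_1-1,\dots,d_n-1)$. For $1\le p\le n$, the bundle $L(-d_p)$ has no cohomology. Let $Z$ be the syzygy bundle that follows the first $n$ terms of the resolution. For $i>0$,
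$$H^i(\tau^*\mathcal A\otimes L)\cong H^{i+n}(\tau^*Z\otimes L)=0 .$$
The identity of $E$ makes $\mathcal O_X$ a subbundle of $E^\vee\otimes E$. So $\pi_*\mathcal O_X$ is a subbundle of $\mathcal A$, and
$$\chi(\tau^*\mathcal A\otimes L)=h^0(\tau^*\mathcal A\otimes L)\ge\sum_{j=0}^{d-1}h^0(L(-j)).\tag{5.2}$$

Put $\varphi_{\alpha,\beta}(x)=(1-u-x)_\alpha(1-x)_\beta$ and $\varphi=\varphi_{k+1,k}$. Then
$$\chi(L(-j))=\prod_{p=1}^n(d_p-j)=d^n\varphi(ju).$$
For $j\le d-1$ this equals $h^0(L(-j))$.

*Step 2: the class of $\mathcal A$.* (Compare the Chern character computation in [LRT].) Write $K_0(\mathbb P^n)_{\mathbb Q}=\mathbb Q[t]/(1-t)^{n+1}$ with $t=[\mathcal O(-1)]$. We claim that
$$[\mathcal A]=\frac{m^2\,t^{d-1}}{1+t+\dots+t^{d-1}}.\tag{5.3}$$
The denominator is a unit. By (5.1), the difference of the two sides is killed by $1-t$, so it is a scalar multiple of $(1-t)^n$. Both sides are fixed by the involution $y(t)\mapsto t^{d-1}y(t^{-1})$. Since $n$ is odd, this involution sends $(1-t)^n$ to its negative. This proves (5.3).

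*Step 3: the Euler characteristic.* Associate to $t^j$ the functional $\psi\mapsto\psi(ju)$ on $\mathbb Q[x]$. Multiples of $(1-t)^{N+1}$ kill polynomials of degree at most $N$. So every power series in $1-t$ defines a functional. Let $\Lambda$ be the one defined by $d\,t^{d-1}/(1+t+\dots+t^{d-1})$. Then (5.2) and (5.3) give
$$r^2\Lambda(\varphi)\ge\frac1d\sum_{j=0}^{d-1}\varphi(ju).\tag{5.4}$$

From the definition, $\Lambda(1)=1$ and
$$\Lambda\bigl(\psi(x)-\psi(x+1)\bigr)=d\,\bigl(\psi(1-u)-\psi(1)\bigr).$$
Take $\psi=\varphi_{\alpha+1,\beta+1}$. The right side vanishes, and
$$\psi(x)-\psi(x+1)=\varphi_{\alpha,\beta}(x)\,\bigl[(\alpha+1-u)(\beta+1)-(\alpha+\beta+2)x\bigr].$$
This expresses $\Lambda(x\varphi_{\alpha,\beta})$ in terms of $\Lambda(\varphi_{\alpha,\beta})$, and yields
$$\Lambda(\varphi_{\alpha+1,\beta})=\frac{(\alpha+1)(\alpha+1-u)}{\alpha+\beta+2}\Lambda(\varphi_{\alpha,\beta}),\qquad
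\Lambda(\varphi_{\alpha,\beta+1})=\frac{(\beta+1)(\beta+1+u)}{\alpha+\beta+2}\Lambda(\varphi_{\alpha,\beta}).$$
By induction we obtain a form of Barnes's first lemma:
$$\Lambda(\varphi_{\alpha,\beta})=\frac{\alpha!\,\beta!\,(1-u)_\alpha(1+u)_\beta}{(\alpha+\beta+1)!}.$$
Substituting this into (5.4) proves the theorem. ∎

For example, $R_1(3)=19/5$. This gives $r\ge2$ on cubic threefolds, which is sharp.

## 6. Proof of Theorem C

An Ulrich bundle restricts to an Ulrich bundle on a smooth hyperplane section. So we may assume $n=2k+1$. The case $k=0$ is trivial. Since $r$ is an integer, Theorem C follows from Theorem 5.1 and the next lemma.

**Lemma 6.1.** *For $k\ge1$ and $d\ge2$, put $\rho_k=R_k(d)/4^k$. Then $\rho_k>(1-2^{-k})^2$. If $d\ge3$, then also $\rho_k\ge c'k^{1/6}$ for an absolute constant $c'>0$.*

*Proof.* Put
$$\gamma_k=\frac{(2k+2)!}{3\cdot4^k\,k!\,(k+1)!},\qquad\text{so that}\qquad\gamma_1=1,\quad\frac{\gamma_{k+1}}{\gamma_k}=\frac{2k+3}{2k+2}.$$
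For $d=2$ we have $\rho_k=\frac32\gamma_k\,k!/(3/2)_k=1$. Assume from now on that $d\ge3$.

*Reduction to an average.* Give $j\in\{0,\dots,d-1\}$ the probability $w_j=\binom{d-j}2/\binom{d+1}3$, and write $\langle\cdot\rangle$ for the mean. Put $x=ju$ and $s=x+u/2\in[0,1]$. The identity $\sum_j\binom j\ell\binom{d-j}2=\binom{d+1}{\ell+3}$ gives
$$\langle s\rangle=\tfrac14,\qquad\bigl\langle(s-\tfrac14)^2\bigr\rangle=\tfrac3{80}(1-4u^2),\qquad\bigl\langle(s-\tfrac14)^3\bigr\rangle=\tfrac1{160}(1-4u^2).\tag{6.1}$$
Since $w_j=3u(1-u-x)(1-x)/(1-u^2)$, the definition of $R_k(d)$ reads
$$\rho_k=\gamma_k\Bigl\langle\Bigl(1-\frac x{k+1-u}\Bigr)\prod_{i=2}^k\frac{(i-s)^2-u^2/4}{i^2-u^2}\Bigr\rangle .$$
The factor indexed by $i$ is at least $(1-s/i)^2$, because $i-s\ge i/2$. The first factor is at least $1-s/(k+1)$, because $2x\le k+1-u$. Hence
$$\rho_k\ge\sigma_k:=\gamma_k\langle H_k(s)\rangle,\qquad H_k(s)=\Bigl(1-\frac s{k+1}\Bigr)\prod_{i=2}^k\Bigl(1-\frac si\Bigr)^2 .$$

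*Monotonicity, and the cases $k\le4$.* We have $H_{k+1}=H_k\cdot(1-\frac s{k+1})(1-\frac s{k+2})$. All three factors are positive and decreasing on $[0,1]$. Chebyshev's sum inequality and $\langle s\rangle=1/4$ give
$$\frac{\sigma_{k+1}}{\sigma_k}\ge\eta_k:=\frac{2k+3}{2k+2}\cdot\frac{4k+3}{4k+4}\cdot\frac{4k+7}{4k+8}=1+\frac{2k-1}{32(k+1)^2(k+2)}>1 .$$
Put $b_k=\gamma_kH_k(1/4)=\frac78\eta_1\cdots\eta_{k-1}$. Both $\sigma_k$ and $b_k$ increase with $k$, and $\sigma_k\ge b_k\ge7/8$. This settles $k\le3$. For $k=4$,
$$b_4=\tfrac78\bigl(\tfrac{385}{384}\bigr)^2\tfrac{513}{512}>0.88>\bigl(\tfrac{15}{16}\bigr)^2 .$$

*The case $k\ge5$, $d\ge4$.* Put $t_i=4/(4i-1)$. Let $e_2,e_3$ be the second and third elementary symmetric functions of the list $t_2,t_2,t_3,t_3,\dots,t_k,t_k,t_{k+1}$. Then $H_k(s)/H_k(1/4)$ is the product of $1-t(s-\frac14)$ over this list.

All roots of $H_k$ are at least $2$, so its fourth derivative is nonnegative on $[0,1]$. Hence $H_k$ is bounded below there by its cubic Taylor polynomial at $1/4$. By (6.1),
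$$\sigma_k\ge b_k\Bigl(1+(1-4u^2)\,\frac{6e_2-e_3}{160}\Bigr).$$
Using $b_k>0.88$ and $1-4u^2\ge3/4$, we get the following bounds.

| $k$ | $e_2>$ | $e_3<$ | $\sigma_k>$ |
|---|---|---|---|
| 5 | 3.90 | 2.91 | 0.96 |
| 6 | 4.89 | 4.24 | 0.98 |
| 7 | 5.83 | 5.66 | 1 |

Since $(31/32)^2<0.94$ and $(63/64)^2<0.97$, this settles $k=5,6$. For $k\ge7$ we have $\sigma_k\ge\sigma_7>1$.

*The case $k\ge5$, $d=3$.* Directly from the definition, $\rho_k=A_k+B_k$, where
$$A_k=\gamma_k\frac{k!}{(4/3)_k},\qquad B_k=\frac{\gamma_k}{3k+2}.$$
We have $A_{k+1}-A_k=A_k/(6k+8)$ and $0<B_k-B_{k+1}<B_k/(2k+2)$. From $\gamma_5=231/128$ we get $A_5>0.9$ and $0.1<B_5<0.11$. So $A_k>4B_k$ for all $k\ge5$, and $\rho_k$ increases in this range. Thus $\rho_k\ge\rho_5>1$.

*Growth.* For $d\ge3$, the condition $s\le1/6$ holds for the first $\lfloor(d+3)/6\rfloor\ge d/8$ values of $j$. The $w_j$ decrease, so this event has probability at least $1/8$. Hence $\rho_k\ge\gamma_kH_k(1/6)/8$. The product formulas give $\gamma_k\asymp k^{1/2}$ and $H_k(1/6)\asymp k^{-1/3}$, and neither quantity depends on $d$. ∎

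## 7. Hodge classes and universal Ulrich bundles

In this section $K=\mathbb C$, $n\ge2$ and $q=\lfloor n/2\rfloor$. The numbering of [BR] is that of the arXiv version.

**Proposition 7.1.** *Let $\mathcal X\subset\mathcal B\times\mathbb P^{n+1}$ be the universal hypersurface over $\mathcal B=|\mathcal O(d)|$. There is a vector bundle on $\mathcal X$, flat over $\mathcal B$, whose restriction to every smooth fibre is Ulrich.*

*Proof.* We carry out the generalized Clifford construction used in [HUB] over the base $\mathcal B$. Let $W=\sum_{I=1}^Ny_I\mu_I$ be the universal equation, where the $\mu_I$ are the monomials of degree $d$ and the $y_I$ are coordinates on $\mathcal B$. Write $y_I\mu_I=\ell_{I,0}\cdots\ell_{I,d-1}$, where each $\ell_{I,i}$ is one of the variables $x_j$, except that $\ell_{I,d-1}$ also carries the factor $y_I$.

Let $\zeta$ be a primitive $d$-th root of unity. On the free module with basis $e_\nu$, for $\nu\in\{0,\dots,d-1\}^N$, define
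$$T_Ie_\nu=\zeta^{\nu_1+\dots+\nu_{I-1}}\,\ell_{I,\nu_I}\,e_{\nu+1_I},$$
where $\nu+1_I$ raises the $I$-th entry by one modulo $d$. Then $T_I^d=y_I\mu_I$, and $T_JT_I=\zeta T_IT_J$ for $I<J$. By the quantum binomial theorem, $T=\sum T_I$ satisfies $T^d=W$.

Put $|\nu|=\sum\nu_I$, and for $i=0,1$ put
$$\mathcal V_i=\bigoplus_{|\nu|\equiv i\bmod d}\mathcal O_{\mathcal B}\bigl(-\lfloor|\nu|/d\rfloor\bigr).$$
Both bundles have rank $d^{N-1}$. When $|\nu|\equiv0$, the operator $T_I$ lowers $\lfloor|\nu|/d\rfloor$ by one if its coefficient contains $y_I$, and preserves it otherwise. So $T$ defines a map
$$\mathcal V_0\boxtimes\mathcal O(-1)\to\mathcal V_1\boxtimes\mathcal O .$$

Since $T^d=W$, this map is injective over each point of $\mathcal B$, and its cokernel is killed by $W$. The cokernel is therefore a sheaf on $\mathcal X$, flat over $\mathcal B$, with a linear resolution on each fibre. The variety $\mathcal X$ is a projective bundle over $\mathbb P^{n+1}$, so it is smooth. By the Auslander–Buchsbaum formula, the cokernel is locally free on $\mathcal X$. ∎

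This contradicts [BR, Theorem 1.2]. The restriction $E$ to a smooth fibre is initialized, $0$-regular and non-split, which contradicts [BR, Corollary 1.4].

For $n\ge4$ and $d\ge5$, the bundle $E$ also satisfies the hypotheses of [BR, Theorem 1.3], since $\operatorname{reg}E^\vee=d-1\le qd-2q-2$. It has no trivial summand, because $H^0(E^\vee)=0$. Yet $H^0(E)\neq0$ injects into $H^q(E\otimes\Omega^q_X)$ by [BR, Proposition 3.5 and Corollary 4.2], which are unaffected by the error below. A simpler counterexample is $\mathcal O_X$ on a quintic fourfold, where $h^{2,2}>1$.

The error is in [BR, Remark 3.11]. It asserts that a class which extends to a local section of the Hodge bundle is killed by the Kodaira–Spencer map. At a general point every class extends in this way, but the Kodaira–Spencer map need not vanish.

Theorem A gives a correct statement, with no generality or regularity hypothesis. Call a class in $H^q(E\otimes\Omega^q_X)$ *ambient* if it comes from $H^q(E\otimes\Omega^q_{\mathbb P^{n+1}})$. For $n$ odd and $E$ ACM, every class is ambient [BR, Proposition 3.5].

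**Corollary 7.2.** *Let $E$ be an ACM bundle on any smooth $X$, with rank below the bound of Theorem A. Then every nonzero ambient class has the form $\sigma\cdot c_1(\mathcal O_X(1))^q$, where $\sigma\in H^0(E)$ spans a trivial direct summand of $E$. The ambient classes form a space of dimension at most $\operatorname{rk}E$.*

*Proof.* By Theorem A, $E$ is a sum of bundles $\mathcal O_X(j)$. By Bott's formula and the restriction sequence, $H^q(\Omega^q_{\mathbb P^{n+1}}(j)|_X)$ vanishes for $j\ne0$, and is spanned by $c_1(\mathcal O(1))^q$ for $j=0$. So every ambient class comes from a section $\sigma$ of the trivial part of $E$. A nonzero section of a trivial bundle spans a direct summand. ∎

## References

- [BES] M. Bläser, D. Eisenbud, F.-O. Schreyer, *Ulrich complexity*, Differential Geom. Appl. 55 (2017), 128–145.
- [BGS] R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, *Cohen–Macaulay modules on hypersurface singularities II*, Invent. Math. 88 (1987), 165–182.
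- [BR] I. Biswas, G. V. Ravindra, *The Hodge rank of ACM bundles and Franchetta's conjecture*, arXiv:2306.03587.
- [Br] W. Bruns, *The Eisenbud–Evans generalized principal ideal theorem and determinantal ideals*, Proc. Amer. Math. Soc. 83 (1981), 19–24.
- [BW] M. K. Brown, M. E. Walker, *Ranks of matrix factorizations and sheaf cohomology*, arXiv:2412.01060.
- [Ei] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980), 35–64.
- [Er1] D. Erman, *A special case of the Buchsbaum–Eisenbud–Horrocks rank conjecture*, arXiv:0902.0316.
- [Er2] D. Erman, *Matrix factorizations of generic polynomials*, arXiv:2112.08864.
- [ES] D. Eisenbud, F.-O. Schreyer, *Betti numbers of graded modules and cohomology of vector bundles*, J. Amer. Math. Soc. 22 (2009), 859–888.
- [HUB] J. Herzog, B. Ulrich, J. Backelin, *Linear maximal Cohen–Macaulay modules over strict complete intersections*, J. Pure Appl. Algebra 71 (1991), 187–202.
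- [K1] *A K-theory obstruction to ranks of Ulrich bundles*, arXiv:2612.10140.
- [K2] *A lower bound on the Ulrich complexity of some complete intersections*, arXiv:2612.13195.
- [LRT] A. F. Lopez, D. Raychaudhury, Y. Takahashi, *A linear lower bound on the Ulrich complexity of hypersurfaces*, arXiv:2607.03944.
- [Po] A. Polishchuk, *Lefschetz type formulas for dg-categories*, arXiv:1111.0728.
- [RT] G. V. Ravindra, A. Tripathi, *Rank 3 ACM bundles on general hypersurfaces in $\mathbb P^5$*, Adv. Math. 355 (2019), 106780.
- [Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.
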